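\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Si}{\Sigma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} \textit{#2}\par\nopagebreak}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A short proof of free boundary curvature estimates]{A short proof of the curvature estimates for stable free boundary minimal hypersurfaces}
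\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the curvature estimates of Guang, Li and Zhou for stable free boundary minimal hypersurfaces of dimension at most six. It requires neither an area bound nor embeddedness, uses no monotonicity formula, and quotes no Bernstein theorem or interior curvature estimate. The main step is an elementary proof of the stable Bernstein theorem in $\R^7$, recently established by Hong, Li and Wang with computer-verified algebra. We derive that theorem from one weighted integral inequality and a power series argument.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $M^{n+1}$ be a Riemannian manifold and $N\subset M$ an embedded hypersurface. A \emph{free boundary minimal hypersurface} is a critical point of area among hypersurfaces whose boundary may slide along $N$. It is \emph{stable} if its second variation is non-negative (see Definition \ref{D:stable}). Guang, Li and Zhou \cite[Theorem 1.1]{GLZ} extended the interior curvature estimates of Schoen--Simon--Yau \cite{SSY} and Schoen--Simon \cite{SS} to this setting, and their result underlies the min-max theory of \cite{LZ}. Our aim is to give a short and self-contained proof of it, in the following stronger form.

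\begin{theorem}\label{T:main}
Let $2\le n\le 6$, let $N^n\subset M^{n+1}$ be an embedded hypersurface, and let $U\subset\subset M$ be open. Every immersed, two-sided, stable free boundary minimal hypersurface $(\Si,\partial\Si)\looparrowright(U,N\cap U)$ satisfies
\[
|A^\Si|^2(x)\le \frac{C_1}{\dist_M^2(x,\partial U)}\qquad\text{for all }x\in\Si,
\]
where $C_1$ depends only on $U$ and $N\cap U$.
\end{theorem}

In \cite{GLZ} it is also assumed that $\Area(\Si)\le C_0$ and that $\Si$ is embedded when $n=6$. The argument there is to blow up, reflect the limit, and apply the Bernstein theorems of \cite{SSY,SS}. Those theorems, like Bellettini's extension \cite{Bel} to immersions with $n=6$, require Euclidean area growth, which is obtained from a boundary monotonicity formula. One can now skip the monotonicity formula by quoting the stable Bernstein theorem.

\begin{theorem}\label{T:Bernstein}
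For $2\le n\le 6$, every complete, connected, two-sided stable minimal hypersurface immersed in $\R^{n+1}$ without boundary is flat.
\end{theorem}

This is due to do Carmo--Peng, Fischer-Colbrie--Schoen and Pogorelov \cite{dCP,FCS,Pog} for $n=2$, to Chodosh--Li \cite{CL} for $n=3$, to Chodosh--Li--Minter--Stryker \cite{CLMS} for $n=4$, to Mazet \cite{Maz} for $n=5$, and to Hong--Li--Wang \cite{HLW} for $n=6$. Quoting it only moves the difficulty elsewhere. The proof in \cite{HLW} improves the integrability of the Green function in three stages, two of which rest on algebraic lemmas verified in Lean and Mathematica, and it ends with a critical case that uses Brendle's sharp isoperimetric inequality. On the other hand, the estimate as stated in \cite{GLZ} already implies Theorem \ref{T:Bernstein} for proper embeddings (Remark \ref{R:area}), so a result of this kind cannot be avoided. We therefore prove Theorem \ref{T:Bernstein} from scratch.

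The proof has two parts. First, on a stable minimal hypersurface of $\R^7$, every function $u>0$ that decays suitably satisfies
\begin{equation}\label{E:intro}
\int u|A|^4\le C\int\frac{(\Delta u+\theta|A|^2u)^2}{u},
\end{equation}
locally uniformly in $\theta\ge0$. This comes from five integrations by parts and one use of stability, and it reduces to the positivity of two explicit polynomials in $\theta$. Second, if $A\not\equiv0$, we try to solve $-\Delta u-\theta|A|^2u=f$ by a power series in $\theta$. Applied to the partial sums, \eqref{E:intro} shows that the radius of convergence is positive and cannot be finite, whereas the maximum principle shows that it is finite.

The closest earlier work is \cite{HLW}, and much of our algebra has a counterpart there: the weighted Bochner and Simons identities, the divergence identity for $A^2$, the bound on $\tr A^4$, a shifted Hessian going back to Colding \cite{Col}, and a test function that is the norm of two simpler ones. That paper also continues an exponent by a hole-filling argument. The difference is that \cite{HLW} varies the power of a fixed Green function, while we keep the power of $u$ equal to one and vary the potential $\theta|A|^2$. For this power the decay needed in \eqref{E:intro} follows from $\Delta|x|^2=2n$ alone, and no critical case arises. In dimension three, positive Jacobi fields were used as weights in \cite{CMR,CCMMR}, and Lynch \cite{Lyn} combined the Bochner formula for their logarithm with Simons' identity. The passage from Theorem \ref{T:Bernstein} to Theorem \ref{T:main} is the blow-up and reflection scheme of \cite{GLZ}, except that we reflect before taking the limit. Besides the equations of Gauss, Codazzi and Simons, we quote only linear elliptic theory and the Arzel\`a--Ascoli theorem for immersions.

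Section \ref{S:definitions} contains the definitions and some linear algebra. In Section \ref{S:weighted} we prove the weighted inequality, and in Section \ref{S:Bernstein} we deduce Theorem \ref{T:Bernstein}. Theorem \ref{T:main} is proved in Section \ref{S:estimates}.

\section{Stable minimal hypersurfaces}\label{S:definitions}

In this section we fix our conventions and record the pointwise facts that we need. The manifolds $M$ and $N$ are smooth and have no boundary, $M$ is connected, $N$ is a closed subset of $M$, and $\partial U\ne\emptyset$.

\begin{definition}\label{D:stable}
An immersed hypersurface $(\Si,\partial\Si)\looparrowright(U,N\cap U)$ is a \emph{free boundary minimal hypersurface} if it is minimal and meets $N$ orthogonally along $\partial\Si$, which may be empty. It is \emph{two-sided} if it has a global unit normal $\nu$. It is then \emph{stable} if
\begin{equation}\label{E:stability}
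\int_\Si\big(|A^\Si|^2+\Ric_M(\nu,\nu)\big)f^2+\int_{\partial\Si}A^N(\nu,\nu)f^2\le\int_\Si|\nabla f|^2
\end{equation}
for all compactly supported Lipschitz functions $f$ on $\Si$. Here $A^\Si$ and $A^N$ are the second fundamental forms of $\Si$ and $N$.
\end{definition}

As usual, $\Si$ is understood to have no edge inside $U$ other than $\partial\Si$. We use only that the closed intrinsic balls about $x\in\Si$ of radius less than $\dist_M(x,\partial U)$ are compact. This holds whenever the immersion into $U$ is proper.

On a minimal hypersurface of Euclidean space we write $A=A^\Si$. By the Codazzi equation, $\nabla A$ is symmetric and trace-free. The equations of Gauss, Codazzi and Simons \cite{Sim} give
\begin{equation}\label{E:GCS}
\Ric=-A^2,\qquad \Div(A^2)=\tfrac12\nabla|A|^2,\qquad \tfrac12\Delta|A|^2=|\nabla A|^2-|A|^4 .
\end{equation}
A dot denotes the inner product of tensors. For a $3$-tensor $T$ we write $T[A]$ for the vector with components $T_{ijk}A_{ij}$, so that $(\nabla A)[A]=\frac12\nabla|A|^2$.

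\begin{lemma}\label{L:algebra}
On $\R^6$, let $A$ and $T$ be symmetric trace-free tensors of orders two and three, and let $Z$ be a vector. Then
\begin{equation}\label{E:algebra}
|AZ|^2\le\tfrac56|A|^2|Z|^2,\qquad \tr A^4\le\tfrac7{10}|A|^4,\qquad |T[A]|^2\le\tfrac34|A|^2|T|^2 .
\end{equation}
Moreover, the tensor
\[
S_{ijk}=\tfrac13\big(A_{ij}Z_k+A_{jk}Z_i+A_{ki}Z_j\big)-\tfrac1{12}\big(\delta_{ij}(AZ)_k+\delta_{jk}(AZ)_i+\delta_{ki}(AZ)_j\big)
\]
is symmetric and trace-free, and
\begin{equation}\label{E:S}
T\cdot S=Z\cdot T[A],\qquad S[A]=\tfrac13|A|^2Z+\tfrac12A^2Z,\qquad |S|^2=\tfrac13|A|^2|Z|^2+\tfrac12|AZ|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of $A$ satisfy $\lambda_1^2=(\lambda_2+\dots+\lambda_6)^2\le5(|A|^2-\lambda_1^2)$, which gives the first inequality. For the second we argue as in \cite{HLW}. The curvature tensor $R_{ijkl}=A_{ik}A_{jl}-A_{il}A_{jk}$ has $|R|^2=2|A|^4-2\tr A^4$ and Ricci tensor $-A^2$. Its Weyl part therefore has squared norm
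\[
|R|^2-\tr A^4+\tfrac1{10}|A|^4=\tfrac{21}{10}|A|^4-3\tr A^4\ge0 .
\]
The trace of $S$ is $(\frac23-\frac8{12})AZ=0$. The first two identities in \eqref{E:S} follow by contraction, and the third by taking $T=S$. Finally, $Z\cdot T[A]\le|T||S|\le(\frac13+\frac5{12})^{1/2}|T||A||Z|$ for every $Z$. This is the third inequality, a form of the refined Kato inequality of \cite{SSY}.
\end{proof}

\section{A weighted integral inequality}\label{S:weighted}

In this section we prove a local version of \eqref{E:intro}. This is the only place where the proof of Theorem \ref{T:Bernstein} draws information from stability.

\begin{proposition}\label{P:weighted}
Let $\Si^6\looparrowright\R^7$ be a two-sided stable minimal hypersurface without boundary, and let $\Theta>0$. There is a constant $C>0$ such that
\begin{equation}\label{E:weighted}
\int_\Si u|A|^4\phi^4\le C\int_\Si\frac{(\Delta u+\theta|A|^2u)^2}{u}\,\phi^4+C\int_\Si u|\nabla\phi|^4
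\end{equation}
for all $\theta\in[0,\Theta]$, all smooth $u>0$, and all compactly supported Lipschitz $\phi\ge0$.
\end{proposition}

\begin{proof}
We argue by contradiction, which saves us from tracking error terms. Put
\[
a=|A|,\qquad Z=-\nabla\log u,\qquad z=|Z|,\qquad H=\nabla Z,\qquad \psi=\frac{\Delta u}{u}+\theta a^2 .
\]
Then $H$ is symmetric and
\begin{equation}\label{E:trace}
\tr H=z^2+\theta a^2-\psi .
\end{equation}
Let $e=|H|^2+|\nabla A|^2+z^4+a^4$. If the assertion fails, then after multiplying $u$ by constants we find a sequence of triples $(\theta,u,\phi)$ along which
\begin{equation}\label{E:normal}
\int e\,u\phi^4=1,\qquad \int\psi^2u\phi^4\to0,\qquad \int u|\nabla\phi|^4\to0 .
\end{equation}
We may assume that $\theta$ converges. Replacing $\theta$ by its limit preserves \eqref{E:normal}, so we may take $\theta$ to be fixed. After passing to a subsequence, the limit
\[
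\av{f}=\lim\int f\,u\phi^4
\]
exists for each of the finitely many expressions $f$ below, all of which satisfy $|f|\le Ce$. By the Cauchy--Schwarz inequality, terms containing a factor $\psi$ have limit zero. Set
\[
V=\av{z^4},\qquad E=\av{a^2z^2},\qquad Q=\av{a^4},\qquad J=\av{|AZ|^2}.
\]
We will show that $\av e=0$, contrary to \eqref{E:normal}.

\step{1}{Five identities.}
If $X$ is a smooth vector field with $|X|\le Ce^{3/4}$, then H\"older's inequality gives
\[
\int(\Div X-Z\cdot X)\,u\phi^4=-4\int u\phi^3X\cdot\nabla\phi\to0 .
\]
Thus $\av{\Div X}=\av{Z\cdot X}$. We apply this to five fields, whose divergences follow from \eqref{E:GCS} and the Bochner formula $\Div H=\nabla\tr H+\Ric(Z)$:
\begin{align*}
\Div(z^2Z)&=2HZ\cdot Z+z^2\tr H, & \Div(a^2Z)&=Z\cdot\nabla a^2+a^2\tr H,\\
\Div(A^2Z)&=A^2\cdot H+\tfrac12Z\cdot\nabla a^2, & \Div(\tfrac12\nabla a^2)&=|\nabla A|^2-a^4,
\end{align*}
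\[
\Div\big(HZ-(\tr H)Z\big)=|H|^2-(\tr H)^2-|AZ|^2 .
\]
Using \eqref{E:trace}, we obtain in turn
\begin{equation}\label{E:five}
\begin{gathered}
\av{HZ\cdot Z}=-\tfrac\theta2E,\qquad \av{Z\cdot\nabla a^2}=-\theta Q,\qquad \av{A^2\cdot H}=J+\tfrac\theta2Q,\\
\av{|\nabla A|^2}=(1-\tfrac\theta2)Q,\qquad \av{|H|^2}=\tfrac\theta2E+\theta^2Q+J .
\end{gathered}
\end{equation}

\step{2}{Two squares.}
For constants $\alpha$ and $\beta$, let $B$ be the trace-free part of $H-\alpha A^2-\beta Z\otimes Z$. By \eqref{E:trace},
\[
|B|^2=|H-\alpha A^2-\beta Z\otimes Z|^2-\tfrac16\big((1-\beta)z^2+(\theta-\alpha)a^2-\psi\big)^2 .
\]
Expanding, and using \eqref{E:five} and $\tr A^4\le\frac7{10}a^4$, we get
\begin{equation}\label{E:B}
\begin{split}
\av{|B|^2}\le{}&\frac{5\beta^2+2\beta-1}{6}\,V+\frac{\theta(1+8\beta)+2\alpha(1-\beta)}{6}\,E\\
&+\frac{25\theta^2-20\alpha\theta+16\alpha^2}{30}\,Q+(1-2\alpha+2\alpha\beta)\,J .
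\end{split}
\end{equation}
The left side is non-negative, so the choice $\alpha=\frac{1+\theta}4$, $\beta=-\frac35$ yields
\begin{equation}\label{E:I}
2V\le(4-15\theta)E+(21\theta^2-3\theta+1)Q+(6-24\theta)J .
\end{equation}

Next, let $S$ be the tensor of Lemma \ref{L:algebra} and put $T=\nabla A+S$. By \eqref{E:S} and \eqref{E:five}, we have $\av{\nabla A\cdot S}=-\frac\theta2Q$ and $\av{|S|^2}=\frac13E+\frac12J$. Hence
\begin{equation}\label{E:T}
\av{|T|^2}=(1-\tfrac32\theta)Q+\tfrac13E+\tfrac12J .
\end{equation}
The inequality $\av{\nabla A\cdot S}^2\le\av{|\nabla A|^2}\av{|S|^2}$ reads
\begin{equation}\label{E:II}
\theta^2Q^2\le(4-2\theta)\,Q\,\big(\tfrac13E+\tfrac12J\big).
\end{equation}

\step{3}{The stability inequality.}
Let $F=(z^2+a^2)^{1/2}$. This function is locally Lipschitz, with $|\nabla F|^2\le e$ almost everywhere. From now on take
\[
\alpha=\tfrac12,\qquad \beta=\tfrac{2\theta-7}{10},\qquad t=\tfrac{5-2\theta}{12}.
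\]
These values are chosen so that the unwanted terms cancel when we add the two identities
\[
BZ=\tfrac12\nabla z^2-\tfrac12A^2Z+\big(tF^2-\tfrac13a^2+\tfrac16\psi\big)Z,\qquad
T[A]=\tfrac12\nabla a^2+\tfrac12A^2Z+\tfrac13a^2Z .
\]
Their sum is $F(\nabla F+tFZ)+\frac16\psi Z$. By \eqref{E:algebra} and the Cauchy--Schwarz inequality,
\[
|BZ+T[A]|\le\sqrt{\tfrac56}\,|B|\,z+\sqrt{\tfrac34}\,|T|\,a\le F\big(\tfrac56|B|^2+\tfrac34|T|^2\big)^{1/2}.
\]
Since $z\le F$, and $\nabla F=0$ almost everywhere on $\{F=0\}$, it follows that
\begin{equation}\label{E:gradF}
\av{|\nabla F+tFZ|^2}\le\tfrac56\av{|B|^2}+\tfrac34\av{|T|^2}.
\end{equation}

Now insert $f=F\sqrt u\,\phi^2$ into the stability inequality $\int a^2f^2\le\int|\nabla f|^2$. We have $\int uF^2\phi^2|\nabla\phi|^2\to0$ by \eqref{E:normal}, so the terms containing $\nabla\phi$ disappear in the limit. Therefore
\begin{align*}
E+Q&\le\av{|\nabla F-\tfrac12FZ|^2}\\
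&=\av{|\nabla F+tFZ|^2}-(t+\tfrac12)\av{Z\cdot\nabla F^2}+(\tfrac14-t^2)(V+E).
\end{align*}
By \eqref{E:five}, $\av{Z\cdot\nabla F^2}=-\theta(E+Q)$. We use \eqref{E:gradF} and multiply by $144$ to get
\[
0\le120\av{|B|^2}+108\av{|T|^2}+(132\theta-24\theta^2-144)(E+Q)+(11+20\theta-4\theta^2)(V+E).
\]
For the present $\alpha$ and $\beta$, \eqref{E:B} says that $120\av{|B|^2}$ is at most
\[
(4\theta^2-20\theta+1)V+(32\theta^2-96\theta+34)E+(100\theta^2-40\theta+16)Q+(24\theta-84)J .
\]
Together with \eqref{E:T}, this gives
\begin{equation}\label{E:III}
0\le12V+(4\theta^2+56\theta-63)E+(76\theta^2-70\theta-20)Q+(24\theta-30)J .
\end{equation}

\step{4}{The contradiction.}
Eliminating $V$ between \eqref{E:I} and \eqref{E:III}, we find
\begin{equation}\label{E:final}
(39+34\theta-4\theta^2)E+(120\theta-6)J\le q\,Q,\qquad q:=202\theta^2-88\theta-14 .
\end{equation}
Suppose that $Q>0$. Then $\theta\le2$, by the formula for $\av{|\nabla A|^2}$. Since $0\le J\le\frac56E$, the left side of \eqref{E:final} is at least $34E$, and so $q\ge0$. The convex function $q$ is negative at $\theta=0$ and at $\theta=0.55$, so $\theta>0.55$. Now \eqref{E:II} shows that $E>0$. Multiplying \eqref{E:final} by $\theta^2$ and using \eqref{E:II}, we obtain
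\[
\tfrac13p_1E+\tfrac12p_2J\le0,
\]
where, in terms of $\tau=\theta-1\in[-0.45,1]$,
\begin{align*}
p_1&=3\theta^2(39+34\theta-4\theta^2)-(4-2\theta)q=7+60\tau+(579+458\tau-12\tau^2)\tau^2,\\
p_2&=2\theta^2(120\theta-6)-(4-2\theta)q=4\big(7+66\tau+(234+161\tau)\tau^2\big).
\end{align*}
On this interval both $p_1$ and $p_2/4$ are at least $7-66|\tau|+160\tau^2$, which is positive because $66^2<4\cdot7\cdot160$. This contradicts $E>0$.

Hence $Q=0$. Then $E=J=0$, since $J\le E\le\sqrt{QV}$, and $V=0$ by \eqref{E:I}. Finally $\av{|H|^2}=\av{|\nabla A|^2}=0$ by \eqref{E:five}, so $\av e=0$.
\end{proof}

\section{Proof of Theorem \ref{T:Bernstein}}\label{S:Bernstein}

In this section we apply Proposition \ref{P:weighted} to the partial sums of a power series. The product $\Si\times\R^{6-n}$ is stable by Fubini's theorem, so we may assume that $n=6$. Let $x:\Si\to\R^7$ be the immersion, translated so that $x(o)=0$ for some $o\in\Si$, and put $\rho=(1+|x|^2)^{1/2}$. Since $\Delta|x|^2=12$, the manifold $\Si$ is non-compact, and
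\begin{equation}\label{E:rho}
-\Delta\rho^{-2}=12\rho^{-4}-8|x^\top|^2\rho^{-6}\ge4\rho^{-4}.
\end{equation}

\begin{lemma}\label{L:Green}
Let $f\ge0$ be a smooth function on $\Si$ with $0<\int f\rho^{-2}<\infty$. There is a smooth function $Gf>0$ with $-\Delta Gf=f$ and $\int\rho^{-4}Gf<\infty$. If two such functions satisfy $f_1\ge\kappa f_2$ for a constant $\kappa>0$, then $Gf_1\ge\kappa\,Gf_2$.
\end{lemma}

\begin{proof}
Fix an exhaustion of $\Si$ by smooth compact domains $\Omega_j$, and solve $-\Delta v_j=f$ in $\Omega_j$ with $v_j=0$ on $\partial\Omega_j$. By the maximum principle, the $v_j$ are non-negative and increase with $j$. Their outward normal derivatives are non-positive, so Green's formula and \eqref{E:rho} give $4\int_{\Omega_j}v_j\rho^{-4}\le\int f\rho^{-2}$. Thus $Gf=\lim v_j$ has the stated integrability and solves the equation in the sense of distributions. It is smooth by elliptic regularity, and positive by the strong maximum principle. The comparison holds on each $\Omega_j$ and passes to the limit.
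\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Bernstein}]
Suppose that $a=|A|$ does not vanish identically. Choose $0\le\chi\in C_c^\infty(\Si)$ with $a^2\chi\not\equiv0$, and set
\[
u_0=G(a^2\chi),\qquad b=\int\frac{a^4\chi^2}{u_0}<\infty .
\]
Pick $\kappa>0$ with $u_0\ge\kappa\chi$. Let $C$ be the constant of Proposition \ref{P:weighted} for $\Theta=2/\kappa$.

\step{1}{Removing the cutoff.}
For $R\ge1$, let $\phi_R$ be the function of $r=\dist_\Si(o,\cdot)$ which equals $1$ for $r\le R$, vanishes for $r\ge2R$, and is linear in between. It has compact support because $\Si$ is complete. Since $|x|\le r$, we have $|\nabla\phi_R|\le3/\rho$, and $\nabla\phi_R$ vanishes where $r<R$. Letting $R\to\infty$ in \eqref{E:weighted}, we conclude that
\begin{equation}\label{E:global}
\int ua^4\le C\int\frac{(\Delta u+\theta a^2u)^2}{u}
\end{equation}
whenever $0\le\theta\le\Theta$ and $u>0$ is smooth with $\int u\rho^{-4}<\infty$.

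\step{2}{The coefficients of the series.}
We claim that the recursion
\[
u_{k+1}=G(a^2u_k),\qquad m_k=\int u_ka^4
\]
is well defined, with every $m_k$ finite. Suppose that $u_0,\dots,u_k$ have been constructed and that $m_j<\infty$ for $j<k$. The function $u=u_0+\dots+u_k$ satisfies $-\Delta u=a^2(\chi+u_0+\dots+u_{k-1})$. Hence
\[
\int\frac{(\Delta u)^2}{u}\le2b+2(m_0+\dots+m_{k-1})<\infty,
\]
and \eqref{E:global} with $\theta=0$ gives $m_k<\infty$. It follows that
\[
\int a^2u_k\rho^{-2}\le m_k^{1/2}\Big(\int u_k\rho^{-4}\Big)^{1/2}<\infty,
\]
so Lemma \ref{L:Green} provides $u_{k+1}$. This proves the claim.

From $u_0\ge\kappa\chi$ we get $u_{k+1}\ge\kappa u_k$ by induction, so $m_k\ge\kappa^km_0>0$. The radius of convergence $\theta_0$ of $\sum m_k\theta^k$ therefore satisfies $\theta_0\le1/\kappa<\Theta$.

\step{3}{The radius of convergence.}
For $0<\theta\le\Theta$, put $u=\sum_{j=0}^k\theta^ju_j$ and $s_k=\sum_{j=0}^k\theta^jm_j$. The equation for $u$ telescopes:
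\[
\Delta u+\theta a^2u=\theta^{k+1}a^2u_k-a^2\chi .
\]
Since $u\ge u_0$ and $u\ge\theta^ku_k$, inequality \eqref{E:global} gives
\begin{equation}\label{E:series}
s_k\le Cb+C\theta^{k+2}m_k=Cb+C\theta^2(s_k-s_{k-1}).
\end{equation}
If $C\theta^2\le\frac12$, then $s_k\le2Cb$ for all $k$. Thus $\theta_0>0$.

Now let $\theta_0<\theta\le\Theta$, so that $s_k\to\infty$, and put $\delta=(2C\Theta^2)^{-1}$. For large $k$ we have $Cb\le s_k/2$, and \eqref{E:series} yields
\[
\theta^km_k=s_k-s_{k-1}\ge\delta s_k .
\]
In particular $s_k\ge(1+\delta)s_{k-1}$ for large $k$, so $\theta^km_k\ge c(1+\delta)^k$ for some $c>0$. Therefore $\theta_0\le\theta/(1+\delta)$. As $\delta$ does not depend on $\theta$, letting $\theta\downarrow\theta_0$ gives a contradiction.
\end{proof}

\section{Curvature estimates}\label{S:estimates}

In this section we deduce Theorem \ref{T:main} by blowing up and reflecting. We use the following standard form of the Arzel\`a--Ascoli theorem for pointed immersions, which requires no area bound. See \cite{Smi} or \cite[Section 3]{Coo}, where the immersions are smooth but only the bounds on local graphs are used.

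\begin{quote}
Let $(\Gamma_i,y_i)$ be pointed two-sided hypersurfaces immersed in $\R^{n+1}$, with $y_i$ mapped to $0$. Suppose there are $\varepsilon,\Lambda>0$ such that, for every $R$ and all large $i$, the intrinsic $R$-ball about $y_i$ is relatively compact, and each of its points has a neighborhood which is a graph of $C^{2,1}$ norm at most $\Lambda$ over the $\varepsilon$-disk in its tangent plane. Then a subsequence converges to a complete, connected, two-sided immersed hypersurface $(\Gamma,y)$. That is, each compact domain of $\Gamma$ containing $y$ embeds in $\Gamma_i$ for large $i$, with $y\mapsto y_i$, in such a way that the immersions converge in $C^2$.
\end{quote}

\begin{proof}[Proof of Theorem \ref{T:main}]
Write $d=\dist_M(\cdot,\partial U)$, which is bounded on $U$. If the theorem fails for some $U$ and $N$, there are hypersurfaces $\Si_i$ and points $x_i\in\Si_i$ with $|A^{\Si_i}|(x_i)\,d(x_i)\to\infty$.

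\step{1}{Rescaling.}
Let $r_i=\big(d(x_i)/|A^{\Si_i}|(x_i)\big)^{1/2}$. Then $r_i/d(x_i)\to0$, so $r_i\to0$, while $r_i|A^{\Si_i}|(x_i)\to\infty$. Choose $y_i$ to maximize $|A^{\Si_i}|(y)\,\big(r_i-\dist_{\Si_i}(x_i,y)\big)$ on the closed intrinsic $r_i$-ball about $x_i$. Put
\[
\lambda_i=|A^{\Si_i}|(y_i),\qquad \ell_i=\tfrac12\big(r_i-\dist_{\Si_i}(x_i,y_i)\big),
\]
and let $D_i$ be the open intrinsic $\ell_i$-ball about $y_i$. By maximality, $\lambda_i\ell_i\to\infty$ and $|A^{\Si_i}|\le2\lambda_i$ on $D_i$.

After passing to a subsequence, the images of the $D_i$ shrink to a point $p\in\overline U$. Choose coordinates about $p$ in which the metric $g$ of $M$ is Euclidean at $p$. If $p\notin N$, take a chart that misses $N$. If $p\in N$, take Fermi coordinates, so that $N=\{t=0\}$ has unit normal $\partial_t$. Move $y_i$ to the origin and dilate the coordinates by $\lambda_i$. The metrics $g_i=\lambda_i^2g$ then tend to the Euclidean metric with all derivatives, uniformly near $D_i$. Consequently, in the Euclidean metric, $D_i$ has $|A|\le3$ for large $i$, its mean curvature tends to zero uniformly, and $|A|(y_i)\to1$. Along $D_i\cap\partial\Si_i$ it meets the hyperplane $P_i$ that represents $N$ orthogonally.

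\step{2}{Reflection and passage to the limit.}
If $D_i\cap\partial\Si_i=\emptyset$, let $\Gamma_i=D_i$. Otherwise let $\Gamma_i$ consist of two copies of $D_i$ glued along the \emph{seam} $D_i\cap\partial\Si_i$, the second copy being immersed through the reflection in $P_i$. Near a point of the seam, $D_i$ is the graph of a function $v$ over half of its tangent plane, with $\partial_tv=0$ on $P_i$. The double $\Gamma_i$ is the graph of the even extension of $v$, which is $C^2$. The normal is tangent to $P_i$ along the seam, so it extends by reflection. Thus $\Gamma_i$ is a two-sided $C^2$ hypersurface without boundary, with $|A|\le3$. Since $\lambda_i\ell_i\to\infty$, its intrinsic ball of any fixed radius about $y_i$ is relatively compact for large $i$.

By the curvature bound, $\Gamma_i$ is near each point of such a ball a graph over a tangent disk of fixed radius, with a uniform $C^2$ bound. A graph centered on the seam is invariant under the reflection. On one half-disk it solves the minimal surface equation of $g_i$ with the Neumann condition $\partial_tv=0$. The $C^2$ bound makes this a uniformly elliptic linear equation with uniformly Lipschitz coefficients. Boundary Schauder estimates \cite[Section 6.7]{GT}, applied twice, bound $v$ in $C^3$ on a smaller half-disk, and hence bound its even extension in $C^{2,1}$. Away from the seam, interior Schauder estimates give the same bound.

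A subsequence of $(\Gamma_i,y_i)$ therefore converges to a complete, connected, two-sided hypersurface $(\Gamma,y)$ with $|A|(y)=1$. It has zero mean curvature, and so it is smooth.

\step{3}{Stability of the limit.}
Let $f\in C_c^1(\Gamma)$, and transplant it to a function $f_i$ on $\Gamma_i$. The restriction of $f_i$ to each copy of $D_i$ is admissible in \eqref{E:stability} for the metric $g_i$. Add the resulting inequalities. In this metric the ambient Ricci curvature is $O(\lambda_i^{-2})$ and $A^N$ is $O(\lambda_i^{-1})$. The support of $f_i$ is covered by a bounded number of the graphs above, so its area and the measure of its intersection with the seam are bounded. In the limit we get $\int_\Gamma|A|^2f^2\le\int_\Gamma|\nabla f|^2$. By Theorem \ref{T:Bernstein}, $\Gamma$ is flat, which contradicts $|A|(y)=1$.
\end{proof}

\begin{remark}\label{R:area}
An area bound controls the area ratios of $\Si$ on compact subsets of $U$, but not uniformly up to $\partial U$. In fact, the estimate of Theorem \ref{T:main} under the hypothesis $\Area(\Si)\le C_0$ already forces every properly embedded two-sided stable minimal hypersurface $\Gamma\subset\R^{n+1}$ to be flat, whatever its area growth. To see this, let $U$ be a bounded union of disjoint balls of radii $r_j\to0$, lying away from $N$. Given $y\in\Gamma$ and $K>0$, map the part of $\Gamma$ within distance $K$ of $y$ into the $j$-th ball by a similarity of ratio $r_j/K$. For large $j$ the image has area at most $C_0$, and the estimate at the center gives $|A^\Gamma|^2(y)\le C_1/K^2$. Now let $K\to\infty$.
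\end{remark}

\end{document}
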